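\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{main}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\PSL}{\mathrm{PSL}_2(\R)}
\newcommand{\SL}{\mathrm{SL}_2(\R)}
\newcommand{\eps}{\varepsilon}

\title{Quasi-morphisms and actions of lattices on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth area-preserving action on the $2$-sphere of an irreducible cocompact lattice in a product of simple Lie groups is smoothly conjugate to an action by isometries. This settles Zimmer's conjecture on the sphere for groups such as the irreducible cocompact lattices of $\SL\times\SL$, which have neither property (T) nor distorted elements. A comparison of two lifts to a circle bundle, taken from Py's construction of quasi-morphisms, is used to show that the group acts by pseudo-rotations. We then prove that their rotation numbers come from an orthogonal representation.
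\end{abstract}

\maketitle

\section{Introduction}

A real function $\phi$ on a group is a \emph{quasi-morphism} if $\phi(gh)-\phi(g)-\phi(h)$ stays bounded. Its homogenization $\lim\phi(g^n)/n$ is invariant under conjugation and additive on abelian subgroups. When the group acts on a space, one obtains quasi-morphisms by integrating an \emph{angle function} against an invariant probability measure. By this we mean a function $\theta(g,x)$ such that
\begin{equation}\label{angle}
|\theta(gh,x)-\theta(g,hx)-\theta(h,x)|\le D .
\end{equation}
In \cite{Py}, P. Py builds angle functions on groups of Hamiltonian diffeomorphisms. He lifts an isotopy to a circle bundle by prequantization, and measures how this lift turns with respect to a second, geometric reference: the circle at infinity, or the derivative. His purpose was a question about the Calabi invariant. We apply this comparison to actions of lattices.

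Zimmer's conjecture predicts that volume-preserving actions of higher-rank lattices in low dimension are isometric; see \cite{Fis}, where quasi-morphisms are mentioned as a possible approach on surfaces. Actions of non-uniform irreducible lattices on surfaces were treated by L. Polterovich \cite{Pol} and by J. Franks and M. Handel \cite{FH2}, using distorted elements. Lattices in simple groups of higher rank were treated by A. Brown, D. Fisher and S. Hurtado \cite{BFH}, using strong property (T). Very recently H. Lee and N. Miller \cite{LM} proved that every smooth area-preserving action of a Kazhdan group on a closed surface is finite.

A cocompact lattice has no distorted element, and it lacks property (T) as soon as one factor of the ambient group does. These works therefore leave the following question open:

\begin{center}
\emph{Is every area-preserving action on the sphere of an irreducible cocompact lattice in a product, for instance in $\SL\times\SL$, isometric?}
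\end{center}

\begin{main}\label{A}
Let $G$ be a connected linear semisimple Lie group with no compact factor and at least two simple factors, and let $\Gamma\subset G$ be an irreducible cocompact lattice. Every action of $\Gamma$ on $S^2$ by area-preserving $C^\infty$ diffeomorphisms is $C^\infty$ conjugate to an action by elements of $\mathrm O(3)$.
\end{main}

Two comments are in order. First, the action can be infinite. A quaternion algebra over a totally real cubic field, ramified at exactly one real place, gives a lattice in $\SL\times\SL$ with dense image in $\mathrm{SO}(3)$. By superrigidity, the theorem says that such Galois conjugates account for all infinite actions. Second, when $\SL$ is a factor, two is a critical dimension. The lattice acts on the plane and on the cylinder $T^*\R P^1$, preserving area, with exponentially growing derivatives. No count of dimensions excludes these local models, and it is Py's comparison that rules them out on the sphere.

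The proof has two halves. Let $|\gamma|$ denote word length. We say that the \emph{derivatives grow subexponentially} if $\log\|\gamma\|_{C^r}=o(|\gamma|)$ for every $r$. By the chain rule it suffices to check this for $r=1$ (see \cite{BFH}). Since an invariant metric can be averaged over a finite set of cosets, we may pass to subgroups of finite index. We thus assume from now on that $G$ has trivial center, that $\Gamma$ is torsion-free, and that it preserves the orientation.

\begin{main}\label{B}
The derivatives of $\Gamma$ grow subexponentially, and each element that acts nontrivially has at most two fixed points.
\end{main}

The general scheme here is that of \cite{BFH}. To analyze hyperbolic measures we use a commuting element that acts isometrically along stable curves, an idea of A. Katok and R. Spatzier \cite{KS}. We also use the time change of B. Kalinin and Katok \cite{KK}, and joinings in the manner of M. Ratner \cite{Rat}.

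The second half does not involve lattices, and replaces strong property (T).

\begin{main}\label{C}
Let $\Delta$ be a finitely generated torsion-free group of exponential growth, made of $C^\infty$ diffeomorphisms of $S^2$ that preserve an area form. Suppose that its derivatives grow subexponentially and that each $f\ne\id$ in $\Delta$ has at most two fixed points. Then there is an injective homomorphism $R:\Delta\to\mathrm O(3)$ such that, for every $f\neq\id$, the eigenvalues of $Df$ at the fixed points of $f$ are eigenvalues of $R(f)$.
\end{main}

Its proof extracts vector fields from elements near the identity, in the spirit of \cite{Ghys,Reb}. These elements come from a pigeonhole argument; a related use of subexponential growth appears in \cite{HKR}.

Section 2 proves Theorem \ref{B}. Section 3, which can be read independently, proves Theorem \ref{C} and then deduces Theorem \ref{A}. We write $S$ for the sphere and $\omega$ for its area form, of total area $1$.

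\section{Lattices in products}

\subsection{Invariant measures on the suspension}

We use the following theorems of Margulis \cite{Mar}, valid for $\Gamma$ and its subgroups of finite index. Nontrivial normal subgroups have finite index, and the abelianization is finite. An unbounded Zariski dense homomorphism to $\PSL$ extends to $G$. The first cohomology vanishes in every finite-dimensional real representation.

Let $A$ be a maximal split connected diagonalizable subgroup of $G$, and $m$ the Haar probability on $B=G/\Gamma$. If $\Gamma$ acts smoothly on a closed manifold $N$, let $Y_N$ be the quotient of $G\times N$ by $(g,x)\mapsto(g\gamma^{-1},\gamma x)$. The group $G$ acts on the left on the bundle $\pi:Y_N\to B$. Call a probability on $Y_N$ \emph{admissible} if it is $A$-invariant, ergodic, and projects to $m$. We need the following result of Brown, F. Rodriguez Hertz and Z. Wang \cite[Proposition 5.1]{BRHW}.

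\smallskip
$(*)$ \emph{An admissible measure is invariant under the root group of every root that is not a positive multiple of one of its fiberwise Lyapunov functionals.}
\smallskip

Let $\theta:\Gamma\times N\to\R$ satisfy $\theta(\gamma\gamma',x)\le\theta(\gamma,\gamma'x)+\theta(\gamma',x)+D$, each $\theta(\gamma,\cdot)$ being within $D$ of a continuous function. Choose a relatively compact fundamental domain $\mathcal F\subset G$. Put $\Theta(g,[g_0,x])=\theta(\gamma,x)$, where $g_0$ and $gg_0\gamma^{-1}$ lie in $\mathcal F$. Using other representatives in a fixed compact set changes this by a bounded amount. With a partition of unity we may thus assume each $\Theta(g,\cdot)$ continuous. The function $\Theta$ is subadditive up to a constant, and is an angle function if $\theta$ is one. For a $g$-invariant probability $\mu$, set
$$\ell_\mu(g)=\lim_{n\to\infty}\frac1n\int\Theta(g^n,y)\,d\mu(y).$$
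This is affine and upper semicontinuous in $\mu$. It is unchanged if $\mu$ is moved by an element commuting with $g$. Hence averaging $\mu$ over an amenable group that commutes with $g$ does not decrease it.

\begin{lemma}\label{measure}
If $\limsup_{|\gamma|\to\infty}\sup_x\theta(\gamma,x)/|\gamma|>0$, there are a simple factor $G_1$ of $G$, an element $a\in A\cap G_1$ and an admissible measure $\mu$ with $\ell_\mu(a)>0$.
\end{lemma}

\begin{proof}
The group $\Gamma$ is quasi-isometric to $G$. By the Cartan decomposition and compactness of the set of directions in $A$, there are $a'\in A$, $c>0$, $n_j\to\infty$ and $y_j$ with $\Theta(a'^{\,n_j},y_j)\ge cn_j$. A limit $\mu$ of the empirical measures of these orbit segments satisfies $\ell_\mu(a')>0$. Average it over $A$. Since $\ell_\mu$ is subadditive on $A$, it is positive on the component $a$ of $a'$ in some simple factor $G_1$.

Write $G=G_1\times G_2$, $A=A_1\times A_2$, and let $A_2N_2$ be an Iwasawa subgroup of $G_2$. Average over $A_1\times A_2N_2$. The projection of the new measure to $B$ is invariant under $A_2N_2$, hence under $G_2$ by Mozes's theorem on epimorphic subgroups \cite{Moz}. It equals $m$, because $\Gamma$ projects densely to $G_1$. A suitable $A$-ergodic component has the required properties.
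\end{proof}

\subsection{Two lifts of an action on a circle}

\begin{proposition}\label{euler}
Let $\Gamma'\subset\Gamma$ have finite index, and let $C$ be either the circle of directions at a point $p\in S$, or a $C^1$ circle embedded in $S$. Then $\Gamma'$ cannot preserve $C$ and act on it as a finite covering of its projective action through a factor $\PSL$ of $G$.
\end{proposition}

\begin{proof}
Suppose it does. Let $\widehat\Gamma$ be the group of lifts of the elements of $\Gamma'$ to the line $\widetilde C$, and let $z$ generate the deck group. The real Euler class of this central extension is a nonzero multiple of the class of the hyperbolic area form of the factor, viewed on the compact locally symmetric space of $\Gamma'$. That form is parallel, hence harmonic, so the class is nonzero. Consequently every homomorphism $\widehat\Gamma\to\R$ kills $z$. Following \cite{Py}, we compare with the prequantization lift, and find a homomorphism that does not.

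In the first case, the group of area-preserving diffeomorphisms fixing $p$ retracts onto the rotations about $p$, by the theorems of Smale and Moser. So an element of $\widehat\Gamma$ determines a homotopy class of Hamiltonian isotopies fixing $p$. Let $H_t$ be the Hamiltonian with mean zero. The prequantization lift turns the fiber over $p$ by $-\int_0^1H_t(p)\,dt$. This is a homomorphism, and its value on a full rotation is $\pm1/2$.

In the second case, $C$ bounds an invariant disc $U$. Let $\eta$ be a primitive of $\omega$ near $U$. The prequantization lift of $\gamma$ over $U$ is given by the function $P_\gamma$ with $dP_\gamma=\gamma^*\eta-\eta$ and $\int_UP_\gamma\,\omega=0$. Invariance of area gives $P_{\gamma\gamma'}=P_\gamma\circ\gamma'+P_{\gamma'}$. Let $F$ be a primitive of $\eta$ on $\widetilde C$. For a lift $\tilde\gamma$, the function $F\circ\tilde\gamma-F-P_\gamma$ is constant on $\widetilde C$. This constant is a homomorphism on $\widehat\Gamma$, and its value on $z$ is $\pm\int_U\omega$.
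\end{proof}

\subsection{Stable and unstable curves}

Until the end of \S\ref{growth}, we suppose that the derivatives do not grow subexponentially. Apply Lemma \ref{measure} to $\log\|D\gamma\|$. We get an admissible measure $\mu$ on $Y=Y_S$ and a one-parameter subgroup $(a^t)$ of $A_1$ with fiberwise exponents $\pm\chi$, where $\chi>0$. Let $E^s,E^u$ be its Oseledets lines.

Let $X\to Y$, $x\mapsto\bar x$, be the bundle of oriented lines tangent to the fibers. Lift $\mu$ to the $A$-invariant measure $\hat\mu$ that gives equal weight to the two orientations of $E^s$. Given a measurable norm on $E^s$, let $e^s(x)$ be the unit vector directing $x$, and define $e^u(x)\in E^u$ by $\omega(e^s,e^u)=1$. For $g\in A$, define the cocycle $\kappa$ by $Dg\,e^s(x)=e^{\kappa(g,x)}e^s(gx)$.

The Pesin stable and unstable curves of $\bar x$ in its fiber have canonical $C^1$ parametrizations $\phi^s_x,\phi^u_x:\R\to Y$, with initial velocities $e^s(x),e^u(x)$ \cite{KK}. The parameter of a point $y$ on the stable curve is
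$$\pm\lim_{t\to\infty}\ \operatorname{length}(a^t[\bar x,y])\,/\,\|Da^te^s(x)\|,$$
and similarly on the unstable curve. It follows that, for $g\in A$,
\begin{equation}\label{affine}
g\phi^s_x(\sigma)=\phi^s_{gx}(e^{\kappa(g,x)}\sigma),\qquad
g\phi^u_x(\tau)=\phi^u_{gx}(e^{-\kappa(g,x)}\tau).
\end{equation}

A compact set $\Lambda$ of oriented stable lines, invariant under reversal of orientation, is \emph{good} if two conditions hold. The restrictions of $\phi^s_x,\phi^u_x$ to $[-1,1]$ depend continuously on $x\in\Lambda$ in the $C^1$ topology. Their velocities are contracted to $0$ by $a^t$ and $a^{-t}$ respectively, uniformly as $t\to+\infty$. By the theorems of Lusin and Egorov, good sets have measure as near $1$ as we wish.

Let $k\in G_1$ and $x,x'\in\Lambda$ satisfy $\pi(x')=k\pi(x)$. Consider the equations
\begin{equation}\label{corner}
\phi^s_x(\sigma)=k^{-1}\phi^u_{x'}(\tau),\qquad
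\phi^u_x(\tau')=k^{-1}\phi^s_{x'}(\sigma').
\end{equation}
Suppose $k$ is near $1$ and $x'$ is near $x$. By the inverse function theorem, each equation has exactly one solution in a fixed small square, of size $O(d(\bar x,k^{-1}\bar x'))$. The two velocities span an area near $1$ at the first intersection, and near $-1$ at the second. In a chart of the fiber we have, uniformly on $\Lambda$,
\begin{equation}\label{linear}
k^{-1}\bar x'-\bar x=\sigma e^s(x)-\tau e^u(x)+o(|\sigma|+|\tau|).
\end{equation}
Conversely, if $k$ is near $1$ and the first equation has a small solution with positive area, then $x'$ is near $x$. Fix a small threshold depending on $\Lambda$. We call the pair $(x,x')$ \emph{close} if $d(k,1)$ and a solution of \eqref{corner} are below this threshold, with positive area at the first intersection.

\subsection{An invariant norm}

\begin{proposition}\label{norm}
Every $b\in A_2$ preserves a measurable norm on $E^s$.
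\end{proposition}

We first prove a density lemma. Let $(u_s)$ be a one-parameter subgroup of $G_1$.

\begin{lemma}\label{density}
Given $r,\epsilon>0$, there is $s_0>0$ with the following property. If $\hat\mu(E)>1-\epsilon$, then for all $z$ outside a set of measure $5\epsilon$ and all $s_1\le s_0$, at least half of the $s\in[0,s_1]$ are such that $E$ contains a point over $u_s\pi(z)$ at distance less than $r$ from $z$.
\end{lemma}

\begin{proof}
Partition $X$ into finitely many cells $Q$ of diameter less than $r$. Let $\hat\mu_\beta$ be the conditional measure over $\beta\in B$, and put $f(\beta)=\hat\mu_\beta(Q)$ and $g(\beta)=\hat\mu_\beta(Q\setminus E)$. Apply the maximal ergodic theorem to $g-f/4$. For $z\in Q$ outside a set of measure $4\hat\mu(Q\setminus E)$, we get
$$\int_0^{s_1}g(u_s\pi z)\,ds\le\frac14\int_0^{s_1}f(u_s\pi z)\,ds\qquad\text{for all }s_1>0.$$
By Lebesgue differentiation, choose $s_0$ independently of $E$ so that, outside a set of total measure $\epsilon$, we have $f(\pi z)>0$ and the mean of $|f(u_s\pi z)-f(\pi z)|$ on $[0,s_1]$ is at most $f(\pi z)/8$ for all $s_1\le s_0$. For the remaining $z$, the inequality $g<f$ holds at $u_s\pi z$ for a proportion at least $\frac34\cdot\frac78-\frac18>\frac12$ of the $s$.
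\end{proof}

\begin{proof}[Proof of Proposition \ref{norm}]
Suppose there is no such norm. We first show that $\mu$ is $G_1$-invariant.

Use the norm $|v|=\int_0^\infty e^{\chi t/2}\|Da^tv\|\,dt$. Then $\kappa(a^t,x)=-\int_0^t\varrho(a^sx)\,ds$, where $\varrho$ lies between two positive constants. Define $t(n,x)$ by $\kappa(a^{t(n,x)}b^n,x)=0$, and put $\Psi_nx=a^{t(n,x)}b^nx$. The $\Psi_n$ describe the action of $b^n$ on the space of $Da^t$-orbits of stable vectors, for which the unit vectors form a cross-section. Hence they form a $\Z$-action preserving $\varrho\hat\mu$.

A real cocycle over a probability-preserving transformation is a coboundary if and only if its distributions are tight \cite{MS}. So there are $c>0$ and integers $n_j$ with $\hat\mu\{t(n_j,\cdot)\ge j\}\ge c$. Here we may choose the sign of $t$, because $t(-n,\Psi_nx)=-t(n,x)$.

Let $(u_s)$ be generated by a root vector, with $a^tu_sa^{-t}=u_{e^{-\alpha t}s}$ and $\alpha>0$; the case $\alpha<0$ is symmetric. Let $\nu$ be the average of the measures $u_s\mu$ against a positive probability density. We claim that $\mu$ is not singular with respect to $\nu$. Otherwise there is an $(a^t)$-invariant Borel set $N_0\subset Y$ with $\mu(N_0)=1$ and $\nu(N_0)=0$. Choose a good set $\Lambda$ above $N_0$, whose complement has very small measure compared with $c$.

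Fix a small $r$, take $n=n_j$ with $j$ large, and apply Lemma \ref{density} to $E=\Lambda\cap\Psi_n\Lambda$. For a set of $(x,s)\in\Lambda\times[0,1]$ of measure at least $c/4$, we obtain the following. The time $t=t(n,x)$ is at least $j$, the point $z=\Psi_nx$ is in $\Lambda$, and there is $z'\in\Lambda$ over $u_{e^{-\alpha t}s}\pi(z)$, within $r$ of $z$, of the form $z'=\Psi_nx'$ with $x'\in\Lambda$. Put $t'=t(n,x')$. Solve \eqref{corner} for $(z,z')$, and apply $(a^tb^n)^{-1}$. By \eqref{affine},
$$\phi^s_x(\sigma)=u_s^{-1}a^{t'-t}\phi^u_{x'}(\tau),\qquad
\phi^u_x(\tau')=u_s^{-1}a^{t'-t}\phi^s_{x'}(\sigma'),$$
with parameters $O(r)$. The areas at both intersections are still near $\pm1$. The first would be small if $t'-t$ were very negative, and the second if $t'-t$ were very positive. Hence $|t'-t|\le C$, where $C$ depends only on $\Lambda$.

It follows that $u_s\bar x$ is within $O(r)$ of the compact set $\bigcup_{|\vartheta|\le C}a^\vartheta\bar\Lambda\subset N_0$. Letting $r\to0$, we get $\nu(N_0)>0$. This proves the claim.

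The class of $\nu$ is $A$-invariant, so $\mu\ll\nu$ by ergodicity. Then $s\mapsto u_s\mu$ is continuous in total variation. The norm $\|u_s\mu-\mu\|$ is unchanged when $s$ is multiplied by $e^{-\alpha t}$, so it is zero. Such subgroups generate $G_1$, which therefore preserves $\mu$.

Now let $k\in G_1$. The line fields $k_*E^s$ and $k_*E^u$ are $b$-invariant. Suppose one of them differs from both $E^s$ and $E^u$ on a set of positive measure. There it is spanned by $v^s+v^u$, with $v^s\in E^s$, $v^u\in E^u$ and $|\omega(v^s,v^u)|=1$, and $\pm v^s$ defines a $b$-invariant norm. Countably many $A$-translates of this set cover almost all of $Y$, contrary to our assumption.

So $G_1$ preserves the pair $\{E^s,E^u\}$. On the resulting double cover of $(Y,\mu)$, the graph of $E^s$ is $a$-invariant, hence $G_1$-invariant by Mautner's phenomenon. Then $k\mapsto\int\log\|Dk|_{E^s}\|\,d\mu$ is a homomorphism $G_1\to\R$ with value $-\chi$ at $a$, which is absurd.
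\end{proof}

In particular, the fiberwise Lyapunov functionals vanish on $A_2$. By $(*)$, the measure $\mu$ is $G_2$-invariant, and so is $\hat\mu$.

\subsection{The centralizer}

Fix $b\in A_2$ with a nontrivial component in each simple factor of $G_2$. From now on we use a $b$-invariant norm. Let $\lambda$ be a typical $b$-ergodic component of $\hat\mu$. It is $G_2$-invariant by Mautner's phenomenon, and it projects to $m$ by Moore's ergodicity theorem. Let $\Lambda$ be a good set with $\lambda(\Lambda)>0.99$.

Let $L$ be the group of automorphisms of $(X,\lambda)$ that commute with $b$ and cover an element of $G_1$. It is a closed subgroup of the Polish group $\operatorname{Aut}(X,\lambda)\times G_1$. The equations \eqref{corner} and the areas at the intersections are preserved by $b$. This gives the following.

\smallskip
\textbf{Observation.} Let $\eta$ be an ergodic $b$-invariant coupling of $\lambda$ with itself, carried by pairs with $\pi(x')=k\pi(x)$. Suppose that close pairs have positive measure. Then almost every pair in $\Lambda\times\Lambda$ is close, and one and the same $(\sigma,\tau,\sigma',\tau')$ solves \eqref{corner} for $\eta$-almost all pairs.
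\smallskip

In particular, the graph of an element $T\in L$ near $1$ has \emph{coordinates} $\delta(T)=(\sigma,\tau)$. They tend to $0$ as $T\to1$, and for $T$ near enough to $1$ they do not change when $\Lambda$ is enlarged. Apply \eqref{linear} at a point $x$ such that $x$, $T'x$ and $TT'x$ all lie in $\Lambda$. As $T,T'\to1$, we obtain
\begin{equation}\label{add}
\delta(TT')=\delta(T)+\delta(T')+o(|\delta(T)|+|\delta(T')|).
\end{equation}

\begin{proposition}\label{central}
Every coupling as in the observation is the graph of an element of $L$. The projection $L\to G_1$ is onto, and its kernel $K$ is compact. The universal covering $\widetilde G_1\to G_1$ has a unique continuous homomorphic lift $\rho:\widetilde G_1\to L$, and the image of $\rho$ commutes with $K$.
\end{proposition}

\begin{proof}
Join two copies of $\eta$ independently over the first coordinate. Each ergodic component of this measure on triples has marginals $\lambda$, so it charges $\Lambda^3$. A power of $b$ thus moves almost every triple $(x,x',x'')$ into $\Lambda^3$. There we have $\phi^u_{x'}(\tau)=\phi^u_{x''}(\tau)$ and $\phi^s_{x'}(\sigma')=\phi^s_{x''}(\sigma')$. Unstable curves that meet coincide, and so do stable curves. Hence $\bar x'$ and $\bar x''$ are joined by a short unstable arc and by a short stable arc. Uniqueness in \eqref{corner} gives $x'=x''$. The same argument applies over the second coordinate, so $\eta$ is the graph of an element of $L$.

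Let $Q\subset\Lambda$ have positive measure and small diameter. For $k$ near $1$, continuity of translations in $L^2(B)$ gives $\int\lambda_\beta(Q)\lambda_{k\beta}(Q)\,dm(\beta)>0$. So some ergodic component of $\int\lambda_\beta\otimes\lambda_{k\beta}\,dm$ charges close pairs. Thus the image of $L$ contains a neighborhood of $1$, and is all of $G_1$.

Take now $\Lambda$ of measure near $1$, and $r>0$ small. Among sufficiently many elements of $K$, two elements $T,T'$ send a set of positive measure to pairs of points of $\Lambda$ at distance less than $r$. By the observation, $(Tx,T'x)$ is a close pair with parameters $O(r)$ for almost every $x$ such that both points are in $\Lambda$. So $T$ and $T'$ are near each other in measure. Hence the closed subgroup $K$ is totally bounded, and therefore compact.

It follows that $L$ is locally compact and almost connected. By the Gleason--Yamabe theorem it is an inverse limit of Lie groups $L/K'$, with $K'\subset K$. In each of them, Levi's theorem provides a lift of $\widetilde G_1$. The identity component of $\operatorname{Aut}(K/K')$ is compact, and $\widetilde G_1$ has no nontrivial continuous homomorphism to a compact group. So this lift centralizes $K/K'$ and is unique. The lifts are therefore compatible, and define $\rho$.
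\end{proof}

\begin{proposition}\label{flow}
For almost every $\lambda$, the flow $(a^t)$ preserves $\lambda$, and $\rho(a^t)=a^t$.
\end{proposition}

\begin{proof}
Encode transformations by their graph measures. The conditions defining $\rho$ are then Borel, so by uniqueness $\rho$ depends measurably on $\lambda$. We may regard $\rho(g)$ as a transformation of $(X,\hat\mu)$. Uniqueness also gives $a\rho(g)a^{-1}=\rho(aga^{-1})$. So the maps $S_j=a^{-s}\rho(a^s)$, where $s=2^{-j}$, preserve each fiber and commute with $a$. Let $D_j(x)$ be the distance between $\bar x$ and $\overline{S_jx}$.

On a component $\lambda$, put $\delta_j=\delta(\rho(a^{2^{-j}}))$. By \eqref{add}, we have $\delta_j=2\delta_{j+1}+o(|\delta_{j+1}|)$. There are thus two possibilities. Either $\delta_j=0$ for large $j$, and then $S_j=\id$, since $S_jx$ and $x$ are the same oriented line on a $b$-invariant set of positive measure. Or $|\delta_j|=2^{-j+o(j)}$, and then \eqref{linear} shows that $j^{-1}\log_2D_j\to-1$ in $\lambda$-measure.

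Suppose that the union $X_1$ of the components of the second kind has positive measure. It is $a$-invariant. Take $n=\lfloor\epsilon j\rfloor$. The fiberwise $C^2$ norms of $a^{\pm n}$ are at most $C^n$. So for small $\epsilon$, these maps are well approximated by their derivatives at distances $2^{-j+o(j)}$. By Oseledets' theorem, for almost every point and large $n$, one of $Da^{\pm n}$ expands any given vector by $e^{\chi n/2}$. Since $S_j$ commutes with $a$, we get
$$\max\big(D_j(a^nx),D_j(a^{-n}x)\big)\ge\tfrac12e^{\chi n/2}D_j(x)$$
outside a subset of $X_1$ whose measure tends to $0$. But the three distances have the same distribution, and are all $2^{-j+o(j)}$. This contradiction shows that $\rho(a^s)=a^s$ for $s=2^{-j}$ and $j$ large. The statement follows by continuity.
\end{proof}

Fix such a $\lambda$. The function $\kappa(a^t,\cdot)$ is $b$-invariant, hence constant and equal to $-\chi t$. If $\delta(T)=(\sigma,\tau)$, then \eqref{affine} gives
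\begin{equation}\label{scale}
\delta(a^tTa^{-t})=(e^{-\chi t}\sigma,\ e^{\chi t}\tau)
\end{equation}
as long as the elements involved are near $1$.

The elements of $K$ commute with $a=\rho(a)$. So by \eqref{scale}, an element of $K$ with small coordinates is trivial. Thus $K$ is finite, and $\rho$ factors through a finite cover $G_1'$ of $G_1$. Apply Proposition \ref{central} to the ergodic components of $\int\lambda_\beta\otimes\lambda_\beta\,dm$. We see that two typical nearby points of $\Lambda$ in the same fiber are equal. Hence $\lambda_\beta$ has atoms, and by ergodicity \emph{each $\lambda_\beta$ is uniformly distributed on a finite set of constant size}.

\subsection{Growth of derivatives}\label{growth}

We now reach a contradiction. Let $E\in\mathfrak g_1$ satisfy $\operatorname{Ad}(a^t)E=e^{wt}E$, and let $(\sigma(s),\tau(s))$ be the coordinates of $\rho(\exp sE)$. If $w=0$, both vanish by \eqref{scale}. If $w<0$, then \eqref{scale} gives $\tau=0$ and $\sigma(e^{wt}s)=e^{-\chi t}\sigma(s)$. Together with \eqref{add}, this forces $\sigma$ to be linear. The case $w>0$ is symmetric.

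Write an element near $1$ as a product of such exponentials. By \eqref{add}, there is a linear map $V:\mathfrak g_1\to\R^2$ such that
$$\delta(\rho(g))=V(\log g)+o(|\log g|),$$
with no error term along eigenvectors. By \eqref{scale}, the kernel of $V$ is spanned by eigenvectors. It is therefore the Lie algebra of the closed subgroup
$$H=\{g\in G_1':\ \overline{\rho(g)x}=g\bar x\ \text{ almost everywhere}\}.$$
Let $\bar\lambda$ be the projection of $\lambda$ to $Y$. Put $\Phi_x(g)=g^{-1}\overline{\rho(g)x}$, a point in the fiber of $\bar x$. We distinguish three cases according to the rank of $V$.

\smallskip
\emph{Rank $0$.} The measure $\bar\lambda$ is $G$-invariant and has finite fibers. So a subgroup $\Gamma'$ of finite index fixes a point $p$, and its derivative representation at $p$ is unbounded because $\chi>0$. This representation is not virtually solvable, since subgroups of finite index have finite abelianization. It is thus Zariski dense. By superrigidity, its projectivization is the projection to a factor $\PSL$. This contradicts Proposition \ref{euler}.

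\smallskip
\emph{Rank $1$.} The simple algebra $\mathfrak g_1$ has a subalgebra of codimension one, so $G_1=\PSL$ and $H^0$ is a connected Borel subgroup. Let $E$ be an eigenvector outside $\ker V$, say with $V(E)=(c,0)$. For $h\in H^0$ and small $s$, the first equation \eqref{corner} gives $\Phi_x(h\exp sE)=\phi^s_x(cs)$. Moreover $\Phi_x(gg_0)=g_0^{-1}\Phi_{\rho(g_0)x}(g)$. Hence, for almost every $x$, the map $\Phi_x$ agrees almost everywhere with a $C^1$ immersion of the circle $H^0\backslash G_1'$.

Identify the fiber over $g\Gamma$ with $S$ by $x\mapsto[g,x]$. Since $\bar\lambda$ is invariant under $G_2$ and $H$, its conditional measures form a $\Gamma$-equivariant family $(\nu_\zeta)$ indexed by $\zeta\in\R P^1$. This family is continuous: its atoms move along the finitely many immersed curves $\Phi_x$, where $x$ runs over the atoms of one typical fiber. The number of atoms is semicontinuous and $\Gamma$-invariant, hence constant. So
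$$Z=\{(\zeta,p):p\in\operatorname{supp}\nu_\zeta\}$$
is a finite covering of $\R P^1$, immersed in $S$.

Consider the set of pairs $(\zeta,\zeta')$ for which the two supports meet. It is closed and $\Gamma$-invariant, hence $G_1$-invariant. It is not all of $\R P^1\times\R P^1$, because $Z$ passes only finitely many times through a given finite set. So it is the diagonal, and $Z$ is embedded. A component of $Z$ contradicts Proposition \ref{euler}.

\smallskip
\emph{Rank $2$.} Choose $E_1,E_2$ with independent images under $V$. Let $g(s)=\exp(s_1E_1)\exp(s_2E_2)$, for $s$ in a small square. By \eqref{linear},
$$d\big(\Phi_x(g(s)),\Phi_x(g(s'))\big)\asymp|s-s'|$$
for almost all $(x,s,s')$ such that $\rho(g(s))x$ and $\rho(g(s'))x$ lie in $\Lambda$. So these maps send Lebesgue measure, restricted to such $s$, to an absolutely continuous measure on the fiber. Consequently $\int g(s)^{-1}\bar\lambda\,ds$ is not singular with respect to the $G$-invariant probability $\mathsf v$ on $Y$ defined by $m$ and $\omega$.

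The points that are $b$-generic for some measure $g\bar\lambda$, with $g\in G_1$, therefore form a $G_1$-invariant set of positive $\mathsf v$-measure. This set maps equivariantly to $G_1/\operatorname{Stab}(\bar\lambda)$, which thus carries a finite invariant measure. The stabilizer contains $(a^t)$, so it equals $G_1$ by Borel's density theorem. Then $\bar\lambda$ itself is not singular with respect to $\mathsf v$. This is impossible, since its fibers are finite.

\smallskip
The first assertion of Theorem \ref{B} is proved.

\subsection{An angle function for pairs of points}

We now compare the rotation of the derivative at two points with that of the chord joining them. This combines the rotation numbers averaged by J.-M. Gambaudo and \'E. Ghys in \cite{GG}. Identify $S$ with the Riemann sphere. For an orientation-preserving diffeomorphism $f$, let $\partial f$ be the complex linear part of its derivative, and put
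$$J_f(x,y)=\frac{\partial f(x)\,\partial f(y)\,(x-y)^2}{(f(x)-f(y))^2}\qquad(x\ne y).$$
This nonzero number does not depend on the M\"obius coordinates used.

For every vector $v$, the argument of $Df(x)v/v$ differs from that of $\partial f(x)$ by less than $\pi/2$. So near the diagonal, $J_f$ has an argument in $(-\pi,\pi)$. The complement of the diagonal is simply connected, and this argument extends to a continuous function $\theta(f,x,y)$ on it. We set $\theta=0$ on the diagonal. The same remark on arguments shows that $\theta$ satisfies \eqref{angle}, and each $\theta(f,\cdot,\cdot)$ is within $\pi$ of a continuous function.

\begin{proposition}\label{sublinear}
We have $\sup_{x,y}|\theta(\gamma,x,y)|=o(|\gamma|)$ on $\Gamma$.
\end{proposition}

\begin{proof}
Otherwise Lemma \ref{measure}, applied to $\theta$ or $-\theta$ with $N=S\times S$, gives an admissible measure $\mu$ for which $\ell_\mu$ is nonzero on $A$. All fiberwise exponents vanish, so $\mu$ is $G$-invariant by $(*)$. Then $g\mapsto\int\Theta(g,\cdot)\,d\mu$ is a quasi-morphism of $G$, with homogenization $\ell_\mu$. On $A$ it is linear and invariant under the Weyl group, hence zero.
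\end{proof}

Let $f\ne\id$ come from $\Gamma$, and suppose that it has three fixed points. By \cite{FH1}, a nontrivial area-preserving diffeomorphism of the sphere with three fixed points has periodic points of arbitrarily high period. Let $P$ consist of three fixed points and one orbit of period at least $2$.

The mapping class of $f$ relative to $P$ has infinite order, since a nontrivial class of finite order is represented by a rotation. It has no pseudo-Anosov piece, since $f$ has zero entropy by subexponential growth. After replacing $f$ by a power, this class is a nontrivial product of Dehn twists along disjoint, essential, nonparallel curves. Choose $z_1,\dots,z_4\in P$ so that exactly one of these curves separates $\{z_1,z_2\}$ from $\{z_3,z_4\}$. Place $z_4$ at infinity, and join the identity to $f$ by an isotopy fixing it. The linking numbers of $(z_1,z_2)$ and of $(z_1,z_3)$ in the plane are then different.

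We now use a theorem of A. Florio \cite{Flo}, which sharpens a lemma of B\'eguin and Boubaker \cite{BB}. For a $C^1$ isotopy of the plane and two distinct points, there is a point of the segment joining them at which the derivative turns the direction of the segment by exactly the angle through which the chord turns.

Apply it to the isotopy from the identity to $f^n$. Up to a bounded error, $\theta(f^n,x,\infty)$ is the rotation angle of the derivative at $x$ plus a number independent of $x$. So $\theta(f^n,\cdot,\infty)$ has oscillation at least $cn$, for some $c>0$ and all large $n$. This contradicts Proposition \ref{sublinear}, and completes the proof of Theorem \ref{B}.

\section{Groups of pseudo-rotations}

\subsection{Rotation numbers}

Let $\Delta$ be as in Theorem \ref{C}, and let $f\in\Delta\setminus\{\id\}$. By the theorems of Lefschetz and Brouwer, $f$ has two fixed points, its \emph{poles}. It has no other periodic point. Blowing up the poles gives a homeomorphism of the closed annulus.

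We recall two results of Franks \cite{Fr1,Fr2}. For an area-preserving homeomorphism of the closed annulus isotopic to the identity, every reduced fraction $p/q$ between two rotation numbers is the rotation number of an orbit of period $q$. An orientation-preserving homeomorphism of the plane without fixed points has no periodic chain of disjoint free discs, a disc being \emph{free} if it is disjoint from its image.

By the first result, all orbits of $f$ in the annulus have the same rotation number $\rot f\in\R/\Z$. Let $|\rot f|$ be its distance to $0$. Part (a) below is due to A. Avila, B. Fayad, P. Le Calvez, D. Xu and Z. Zhang \cite{AFLXZ}; we recall the argument.

\begin{proposition}\label{rigid}
There is a constant $C$ with the following property. Let $M\ge1$ bound the $C^2$ norm of $f$.

\emph{(a)} We have $d_{C^0}(f,\id)\le CM|\rot f|^{1/2}$.

\emph{(b)} If at some point $x$ the $1$-jet of $f$ is within $\delta$ of that of the identity, then $|\rot f|\le C(M\delta)^{1/2}$.
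\end{proposition}

\begin{proof}
(a) Choose the lift $\tilde f$ whose rotation number has absolute value $|\rot f|$. It has no fixed point in the open strip. Let $U$ be a free disc. At the first return to $U$, a lifted orbit has moved by some number $l$ of deck transformations. By the second result of Franks, $l$ never vanishes and has constant sign. The ergodic theorem and Kac's lemma give
$$\int_U\omega\le\int_U|l|\,\omega\le|\rot f|.$$
Finally, the ball with center $z$ and radius $d(z,f(z))/(1+M)$ is free.

(b) We may assume that $M\delta$ is small, and work in a chart. Let $U$ be the ball with center $x$ and radius $r=(\delta/M)^{1/2}$. On $U$ we have $\|Df-I\|\le2(M\delta)^{1/2}$ and $|f(z)-z|\le3\delta$. If $U$ contains a pole, we are done.

Otherwise, choose an area-preserving homeomorphism $\varphi$, supported in the ball $U'$ with center $x$ and radius $2\delta$, that sends $f(x)$ to $x$. Put $f'=\varphi f$ and $q=\lfloor r/10\delta\rfloor$. An orbit of $f'$ starting in $U'$ stays in $U$ for $q$ steps. Take the lift of $f'$ that fixes the lifts of $x$.

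If $|\rot f|>1/q$, then $f'$ has an interior orbit of period $q$ and rotation number $\pm1/q$, because $f'=f$ near the poles. This is not an orbit of $f$, so it meets $U'$ and is contained in $U$. Its rotation number is then $0$, a contradiction. So $|\rot f|\le1/q$.
\end{proof}

Applying (a) to the powers of $f$, we see that $\rot f$ is irrational. So at a pole, $Df$ is conjugate to the rotation of angle $\pm2\pi\rot f$. In particular, no element of $\Delta$ has a hyperbolic fixed point. Combining (a) and (b) gives
\begin{equation}\label{unique}
d_{C^0}(f,\id)\le CM^2\delta^{1/4}.
\end{equation}
Thus an element of $\Delta$ that is near the identity at one point is near it everywhere.

\subsection{Construction of the representation $R$}

The ball of radius $n$ in $\Delta$ has exponentially many elements. Their $1$-jets at a given point lie in a region of size $e^{o(n)}$ in a fixed manifold. So two of these jets are exponentially close. By \eqref{unique}, there are $c_0>0$ and elements $g_n$ of length at most $2n$ such that
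$$0<\eps_n:=d_{C^0}(g_n,\id)\le e^{-c_0n}$$
for large $n$. We now drop the index $n$, and pass to subsequences freely.

A sequence of numbers is \emph{tame} if it is at most $\eps^{-o(1)}$ in absolute value. It is \emph{negligible} if it is $O(\eps^c)$ for some $c>0$. A sequence of functions is tame if each of its $C^r$ norms is. By the interpolation inequalities, a tame sequence that is negligible in $L^2$ is negligible in every $C^r$.

View maps of $S$ as taking values in $\R^3$. The sequence $g$ is tame, and so is $(g-\id)/\eps$, again by interpolation. Up to errors $\eps^{1-o(1)}$, the latter is a tangent vector field with zero divergence. Hodge theory therefore gives a tame function $H$ of mean zero, with Hamiltonian field $X_H$, such that
$$g=\id+\eps X_H+O(\eps^{2-o(1)})$$
in every $C^r$. By interpolation, $\|H\|_{L^2}\ge\eps^{o(1)}$. For fixed $\gamma\in\Delta$, the conjugate $\gamma^{-1}g\gamma$ has the same expansion with $H\circ\gamma$ in place of $H$.

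We may assume that, for every finite family $\gamma_1,\dots,\gamma_k$ in $\Delta$, the Gram determinant of the $H\circ\gamma_i$ in $L^2$ either is negligible or has tame inverse. In the second case we call the family \emph{independent}. Let $E$ be the span of the $H\circ\gamma_i$ for an independent family.

A unit vector $F\in E$ has the form $\sum c_iH\circ\gamma_i$ with tame coefficients $c_i$. The element
$$w=\prod_i(\gamma_i^{-1}g\gamma_i)^{\lfloor c_i\eps^{-1/2}\rfloor}\in\Delta$$
then satisfies, in every $C^r$,
\begin{equation}\label{step}
w=\id+\eps^{1/2}X_F+O(\eps^{1-o(1)}).
\end{equation}

\begin{proposition}\label{jets}
Fix $x\in S$ and a chart at $x$. For unit vectors $F\in E$, we have
$$|dF(x)|+|\operatorname{tr}\operatorname{Hess}F(x)|\ge\eps^{o(1)}.$$
In particular $\dim E\le3$.
\end{proposition}

\begin{proof}
Suppose first that $dF(x)$ and $\operatorname{Hess}F(x)$ are both $O(\eps^c)$ along a subsequence, with $0<c<1/4$. Let $t=\eps^{c/10}$. By \eqref{step} and Gronwall's lemma, $w^{\lfloor t\eps^{-1/2}\rfloor}$ is within $\eps^{1/2-o(1)}$, in $C^2$, of the time $t$ map of $X_F$. It is therefore bounded in $C^2$, and its $1$-jet at $x$ is within $\eps^{c-o(1)}$ of the identity. But it moves some point by at least $\eps^{c/10+o(1)}$. This contradicts \eqref{unique}.

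Next we note the following. Suppose that $dF(x)$ is negligible and that $\operatorname{Hess}F(x)$ has tame inverse. Newton's method, applied to $\eps^{-1/2}(w-\id)$, gives a fixed point of $w$ at negligible distance from $x$. At that point, $\eps^{-1/2}(Dw-I)$ differs negligibly from $DX_F(x)$.

If the proposition fails, then $dF(x)$ and the trace of the Hessian are negligible along a subsequence. By the first step, the Hessian is then indefinite with tame inverse. The fixed point of $w$ just found is hyperbolic, which is impossible.
\end{proof}

Choose an independent family of maximal size $k\le3$. For each $\gamma$, the function $H\circ\gamma$ is then at negligible distance from $E$. So the isometry $F\mapsto F\circ\gamma^{-1}$ of $L^2$ preserves $E$ up to a negligible error. Let $R_n(\gamma)$ be the matrix of its compression to $E$ in an orthonormal basis. Along a subsequence, these matrices converge to a representation $R:\Delta\to\mathrm O(k)$.

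Let $f\ne\id$ have a pole $p$, and suppose that $e^{2\pi i\rot f}$ is not an eigenvalue of $R(f)$. The linear map $F\mapsto dF(p)$ intertwines $R_n(f)$ with the action of $f$ on $T_p^*S$, up to a negligible error. The two spectra stay apart, so this linear map is negligible. Proposition \ref{jets} then forces $k=1$.

It remains to exclude $k=1$. In that case a unit vector $F$ satisfies $F\circ f=\pm F$ up to a negligible error, for every $f$. At a pole $p$ of any nontrivial element, $dF(p)$ is negligible. The Hessian at $p$ is nearly invariant, up to sign, under an irrational rotation. So it differs negligibly from a multiple of the invariant quadratic form, and by Proposition \ref{jets} it has tame inverse.

As in the proof of that proposition, $w$ has a fixed point near $p$. Since $w\ne\id$ has only two fixed points, all nontrivial elements of $\Delta$ have the same two poles. Then $\rot$ is an injective homomorphism to $\R/\Z$. This is incompatible with exponential growth.

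So $e^{\pm2\pi i\rot f}$ are eigenvalues of $R(f)$ for every $f\ne\id$, and in particular $R$ is injective. Composing with the inclusion $\mathrm O(k)\subset\mathrm O(3)$ proves Theorem \ref{C}.

\subsection{The invariant metric}

We finally prove Theorem \ref{A}. If the action has finite image, it preserves a metric. Otherwise it is faithful, by the normal subgroup theorem. The group $\Gamma$ has exponential growth, so Theorems \ref{B} and \ref{C} apply.

After passing to a subgroup of index at most two, we get an injective homomorphism $R:\Gamma\to\mathrm{SO}(3)$ with $|\rot\gamma|\le C\|R(\gamma)-I\|$. Its image is dense, since $\Gamma$ is not virtually abelian. As $H^1(\Gamma,\mathfrak{so}(3))=0$, the representation $R$ is locally rigid. It is therefore conjugate to one with algebraic entries.

Let $\nu$ be the uniform measure on a finite symmetric generating set containing $1$. By the theorem of J. Bourgain and A. Gamburd \cite{BG}, a dense subgroup generated by matrices with algebraic entries has a spectral gap on $L^2(\mathrm{SO}(3))$. Smoothing a Lipschitz function at an exponentially small scale, we deduce that $R_*\nu^{*n}$ is within $Ce^{-cn}$ of Haar measure in the Wasserstein distance.

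Let $h_0$ be a Riemannian metric with area form $\omega$. For $\gamma,\gamma'$ of length at most $n+1$, apply Proposition \ref{rigid}(a) to $\gamma'\gamma^{-1}$. Together with subexponential growth and interpolation, it gives
$$\|\gamma^*h_0-\gamma'^*h_0\|_{C^r}\le e^{o(n)}\,\|R(\gamma)-R(\gamma')\|^{1/4}$$
for every $r$. Put $h_n=\sum_\gamma\nu^{*n}(\gamma)\,\gamma^*h_0$. Integrate the last inequality against an optimal coupling of $\nu^{*n}$ with $\nu^{*(n+1)}$. We find that $h_{n+1}-h_n$ is exponentially small in every $C^r$. In the same way, $s^*h_n-h_n$ is exponentially small for each generator $s$.

Hence $h_n$ converges to a smooth invariant symmetric tensor $h$. By concavity of the square root of the determinant, the area form of each $h_n$ is at least $\omega$. So $h$ is positive definite.

Thus $\Gamma$, and after averaging the original lattice as well, preserves a smooth Riemannian metric. By uniformization, its action is smoothly conjugate into a compact group of conformal and anticonformal maps of the round sphere. Such a group is conjugate into $\mathrm O(3)$. This proves Theorem \ref{A}.

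\end{document}
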